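# Sum-of-squares certificates for the tensor spectral norm: lower bounds up to linear degree, and the sharp convergence rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a Gaussian tensor of order $d\ge3$ on $\mathbb R^n$, we prove that level $k$ of the sum-of-squares hierarchy overestimates the maximum on the sphere by a factor of at least $c_d\,(n/(k\log(en/k)))^{(d-2)/4}$, for all $d\le k\le n$. This matches the known upper bounds up to logarithmic factors. It also shows that every constant-factor certificate needs degree linear in $n$. The proof rests on an exact factorization of the pseudo-calibrated moment matrix, obtained by breaking ties between minimum cuts at random. We also determine the worst-case relative error of the hierarchy above linear degree: it has order $(n/k)^4$, uniformly in $n$ and $k$.

## 1. Introduction

For $A\in(\mathbb R^n)^{\otimes d}$ put $f_A(x)=\langle A,x^{\otimes d}\rangle$. We write $\max f$ and $\|f\|_\infty$ for the maxima of $f$ and $|f|$ on the unit sphere. If $A$ is symmetric of order three, its best rank-one approximation has squared error $\|A\|^2-\rho(A)^2$, where $\rho(A)=\max f_A$. Certifying an approximation therefore means bounding $\max f_A$ from above.

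The standard certificates are sums of squares. A *pseudo-expectation of level $k$* is a linear functional $L$ on polynomials of degree at most $2k$ such that $L(1)=1$, $L(p^2)\ge0$ for $\deg p\le k$, and $L$ annihilates the polynomials that vanish on the sphere. By semidefinite duality,
$$
\operatorname{sos}_k(f):=\max_L L(f)=\inf\Big\{\lambda:\ \lambda-f=\sum_i p_i^2\text{ on the sphere},\ \deg p_i\le k\Big\}.
$$
Nie and Wang [2] use such relaxations for rank-one approximation. In the low-rank certification scheme of Hu, Sun and Toh [1], dual feasibility means that a constant minus a cubic form is such a sum of squares. We ask how large $k$ must be, for typical tensors and in the worst case.

### Random tensors

Let $Y\in(\mathbb R^n)^{\otimes d}$ have independent standard Gaussian entries. Then $\max f_Y$ has order $\sqrt n$, in expectation and with high probability. Bounding it is the certification problem of tensor PCA [3]. The following was known.

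* **Upper bounds.** Hopkins, Shi and Steurer [4] treated the lowest level. Bhattiprolu, Guruswami and Lee [5] obtained the tradeoff $\operatorname{sos}_k(f_Y)\le\sqrt n\,(n/k)^{(d-2)/4}\operatorname{polylog}n$; see also [6]. Kikuchi matrices give the same tradeoff for detection [7, 8].
* **Predictions.** The low-degree likelihood ratio suggests that this tradeoff is optimal [9]. That calculation does not itself give a sum-of-squares lower bound.
* **Lower bounds.** Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer [10], and Potechin and Rajendran [11], showed $\operatorname{sos}_k(f_Y)\ge n^{d/4-\epsilon}$ for $k\le n^{c\epsilon}$. Here $\epsilon$ is sufficiently small and $c>0$ is an unspecified constant.

We prove the predicted tradeoff over the whole range.

**Theorem 1.** *For each $d\ge3$ there is $c>0$ such that, for $d\le k\le n$, with probability at least $1-e^{-cn}$,*
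$$
\operatorname{sos}_k(f_Y)\ \ge\ c\,\sqrt n\,\Big(\frac{n}{k\log(en/k)}\Big)^{(d-2)/4}.
$$

For $d=3$ and $0<\epsilon<1/4$, certifying $\max f_Y\le n^{3/4-\epsilon}$ therefore needs level $\Omega(n^{4\epsilon}/\log n)$, and the exponent $4\epsilon$ is optimal. Certifying the maximum within any fixed factor needs level $\Omega(n)$, so the semidefinite program has exponential size. For $k=o(n)$ a gap of logarithmic factors remains.

### The worst case

Fang and Fawzi [12] bounded the relative error by $C_d(n/k)^2$ for $k\ge C_dn$. Blomenhofer et al. [13] recently announced, with Lean proofs, the rate $O(k^{-4})$ for regular constraint sets, including the sphere, and a matching example on the cube. Their constants depend on the dimension in an unspecified way. We determine the joint dependence on $n$ and $k$.

**Theorem 2.**

*(a) For each $d\ge3$ there is $C_d$ such that, for $n\ge3$, $k\ge C_dn$ and $\deg f\le d$,*
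$$\operatorname{sos}_k(f)-\max f\le C_d\,(n/k)^4\,\|f\|_\infty .$$

*(b) There are absolute constants $c,n_0>0$ such that, for all $k\ge n\ge n_0$, some nonzero cubic form $f$ on $\mathbb R^n$ satisfies*
$$\operatorname{sos}_k(f)-\max f\ge c\,(n/k)^4\,\|f\|_\infty .$$

Together the theorems give the following, for large $n$ and $0<\epsilon\le1$. The least level that determines the squared best rank-one error of every symmetric third-order tensor $A$ to within $\epsilon\rho(A)^2$ is $\Theta(n\,\epsilon^{-1/4})$.

### Method

Theorem 1 uses pseudo-calibration, introduced by Barak et al. [14], written in tensor-network diagrams as in [15]. The analyses in [10, 11, 14] cut each diagram at its leftmost and rightmost minimum separators. They must then bound the spectral norms of the middle pieces and of recursively generated intersection terms.

We instead make the minimum cut unique by a random perturbation, in the spirit of the isolation lemma [16]. This gives an exact factorization with no middle piece (Section 2). The large terms in each factor cancel, by an Euler characteristic argument modelled on the hull complex of Bayer and Sturmfels [17] (Section 3). A second moment estimate then suffices.

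Theorem 2(b) follows by rescaling Theorem 1. Part (a) combines squared kernels, as in [12], with a dimension-free local inequality inspired by Fefferman and Phong [18].

We use standard facts on Wick products and Gaussian hypercontractivity [20], and Gaussian concentration. Constants $c,C>0$ depend only on $d$ and may change from line to line.

## 2. An exact factorization

In Sections 2–4, $x$ is a standard Gaussian vector in $\mathbb R^n$, independent of $Y$. Define polynomials $w_v$ by
$$\exp\big(\beta f_Y(x)-\beta^2|x|^{2d}/2\big)=\sum_{v\ge0}\beta^vw_v(x).$$
With $M$ ranging over the partial matchings of $[v]=\{1,\dots,v\}$, we have
$$
w_v=\frac1{v!}\sum_M(-1)^{|M|}f_Y^{\,v-2|M|}\,|x|^{2d|M|},\qquad
\mathbb E_Y\,w_v(x)w_{v'}(x')=\delta_{vv'}\frac{\langle x,x'\rangle^{dv}}{v!}.\tag{1}
$$
Let $\mathcal P_k$ be the space of polynomials of degree at most $k$, with inner product $\mathbb E_x[pq]$.

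**Proposition 3.** *Let $1\le k\le D$ and $dD\le n$, and put $R=5\sqrt{ndD}$. There are linear maps $G_0,\dots,G_D$ from $\mathcal P_k$ to a Euclidean space, where $G_v$ is a polynomial in $Y$ of degree at most $v$, such that for $v\le D$*
$$
\mathbb E_x[p\,q\,w_v]=\sum_{i+i'=v}\langle G_ip,G_{i'}q\rangle\qquad(p,q\in\mathcal P_k),\tag{2}
$$
$$
\mathbb E_Y\|G_v\|_{\rm HS}^2\le\Big(\frac{eR}{k}\Big)^{2k}\frac{(4R^d)^v}{v!}.\tag{3}
$$

This section constructs $G_v$ and proves (2). Section 3 proves (3).

### Diagrams

Take vertices $1,\dots,v$, and give each vertex $u$ the *ports* $(u,1),\dots,(u,d)$. Add $j$ labelled input ports and $b$ labelled output ports. A *diagram* $\Gamma\in\mathcal D(v,j,b)$ is a partition of these $dv+j+b$ ports into pairs, called *edges*, such that no edge joins two inputs or two outputs.

Let $M$ be a partial matching of $[v]$. For each $\{u,u'\}\in M$ and each $r\in[d]$, join $(u,r)$ to $(u',r)$ by a *link*. Edges and links together form disjoint paths and cycles. We call the cycles *loops* and denote their number by $\ell(\Gamma,M)$.

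Define a linear map $[\Gamma,M]:(\mathbb R^n)^{\otimes j}\to(\mathbb R^n)^{\otimes b}$ as follows. To compute a matrix entry, fix the labels in $[n]$ of the inputs and outputs. Sum over all labellings of the other ports for which the two ends of every edge and of every link have equal labels. The summand is the product, over unmatched vertices $u$, of the entry of $Y$ indexed by the ports of $u$.

For a symmetric $j$-tensor $P$, put $H_j(P)=\,:\!\langle P,x^{\otimes j}\rangle\!:/\sqrt{j!}$, where the colons denote Wick ordering in $x$. These maps identify $\mathcal P_k$ isometrically with $\bigoplus_{j\le k}\operatorname{Sym}^j(\mathbb R^n)$. Wick's formula and (1) give
$$
\mathbb E_x[H_j(P)H_{j'}(Q)w_v]=\frac1{v!\sqrt{j!\,j'!}}\sum_{\Gamma\in\mathcal D(v,j,j')}\sum_M(-1)^{|M|}\langle Q,[\Gamma,M]P\rangle.\tag{4}
$$

### Random minimum cuts

For $S\subseteq[v]$, let $\operatorname{cut}(S)$ be the number of edges with exactly one end in the set formed by the inputs and the ports of $S$. Thus $\operatorname{cut}(\emptyset)=j$ and $\operatorname{cut}([v])=b$ for $\Gamma\in\mathcal D(v,j,b)$.

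Let $h_1,\dots,h_v$ be independent and uniform on $[-\frac1{D+1},\frac1{D+1}]$, so that $\sum_u|h_u|<1$. Put
$$\kappa(S)=\operatorname{cut}(S)+\sum_{u\in S}h_u .$$
This function is submodular: $\kappa(S)+\kappa(S')\ge\kappa(S\cap S')+\kappa(S\cup S')$.

A set *splits* a pair if it contains exactly one of its elements. Call $S$ *$M$-closed* if it splits no pair of $M$. Call $(\Gamma,M)$ *minimal for $h$* if $\kappa(S)\ge\kappa([v])$ for all $M$-closed $S$. Define
$$
\mu(\Gamma,M)=\Pr_h\big[(\Gamma,M)\text{ is minimal for }h\big],
$$
$$
G_v^{b,j}=\frac1{v!\sqrt{j!\,b!}}\sum_{\Gamma\in\mathcal D(v,j,b)}\sum_M(-1)^{|M|}\mu(\Gamma,M)\,[\Gamma,M].\tag{5}
$$
Taking $S=\emptyset$ shows that $\mu=0$ when $b>j$. The blocks (5) therefore define a map $G_v:\mathcal P_k\to\bigoplus_{b\le k}(\mathbb R^n)^{\otimes b}$.

### Proof of (2)

Fix $(\Gamma,M)$ in (4) and an $M$-closed set $S$. Order the $b=\operatorname{cut}(S)$ cut edges and sever them. This produces two diagrams with matchings:

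* $(\Gamma_1,M_1)$, on the vertices of $S$, whose inputs are the inputs of $\Gamma$;
* $(\Gamma_2,M_2)$, on the other vertices, whose inputs are the outputs of $\Gamma$.

In both, the outputs are the severed ends. We have
$$\langle Q,[\Gamma,M]P\rangle=\langle[\Gamma_1,M_1]P,\ [\Gamma_2,M_2]Q\rangle .$$

The $M$-closed sets are closed under union and intersection. By submodularity, $S$ minimizes $\kappa$ among them if and only if it does so both among its $M$-closed subsets and among its $M$-closed supersets. The first condition says that $(\Gamma_1,M_1)$ is minimal for $h|_S$. The second says that $(\Gamma_2,M_2)$ is minimal for $-h|_{[v]\setminus S}$.

These two events are independent, the law of $h$ is symmetric, and the minimizer is almost surely unique. Hence
$$
1=\sum_{S\ M\text{-closed}}\mu(\Gamma_1,M_1)\,\mu(\Gamma_2,M_2).\tag{6}
$$

Insert (6) into (4). For fixed $S$ of size $i$, gluing is a bijection from the quadruples $(\Gamma_1,M_1,\Gamma_2,M_2)$ with $b$ outputs onto the triples consisting of $\Gamma$, $M$ and an ordering of the $b$ cut edges. There are $\binom vi$ sets $S$ and $b!$ orderings, and
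$$\frac1{v!}\binom vi\frac1{b!}=\frac1{i!\,(v-i)!\,b!}.$$
This agrees with the normalization in (5), and (2) follows. ∎

## 3. The size of the factors

Write $:\![\Gamma,M]\!:$ for the map obtained by Wick-ordering, now in $Y$, the products that define $[\Gamma,M]$. Contracting the copies of $Y$ at two vertices imposes exactly the constraints given by the links between them. Therefore
$$[\Gamma,M']=\sum_{M\supseteq M'}:\![\Gamma,M]\!:$$
and (5) becomes
$$
G_v^{b,j}=\frac1{v!\sqrt{j!\,b!}}\sum_{\Gamma,M}\Delta(\Gamma,M):\![\Gamma,M]\!:\,,\qquad
\Delta(\Gamma,M)=\sum_{M'\subseteq M}(-1)^{|M'|}\mu(\Gamma,M').\tag{7}
$$
Clearly $|\Delta(\Gamma,M)|\le2^{|M|}$. Each loop contributes a factor $n$, and there can be as many as $d|M|$ loops. The next lemma shows that all terms with more than half that number cancel.

**Lemma 4.** *If $\Delta(\Gamma,M)\ne0$, then $\ell(\Gamma,M)\le d|M|/2$.*

*Proof.* We may assume $M\neq\emptyset$. Let $\chi(M')$ be the indicator that $(\Gamma,M')$ is minimal for $h$. Since $\Delta(\Gamma,M)\neq0$, we can fix $h$ such that
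$$\sum_{M'\subseteq M}(-1)^{|M'|}\chi(M')\ne0.\tag{8}$$

**Step 1: capacities for which every pair is split by a minimum cut.** For $z\in\mathbb R_{\ge0}^M$, let $\kappa_z(S)$ be $\kappa(S)$ plus the sum of $z_e$ over the pairs $e$ split by $S$. Consider the polyhedron
$$Z=\{z\in\mathbb R_{\ge0}^M:\ \kappa_z(S)\ge\kappa([v])\text{ for all }S\subseteq[v]\}.$$
Then $\chi(M')=1$ exactly when the face $\{z\in Z:z_e=0\text{ for }e\notin M'\}$ is nonempty.

For any nonempty polyhedron in the nonnegative orthant, the sum of $(-1)^{\dim F}$ over its nonempty bounded faces $F$ equals $1$. To see this, intersect it with $\{\sum z_e\le t\}$ for large $t$ and apply Euler's relation. Each unbounded face gives two faces of the resulting polytope, and their contributions cancel.

Let $\operatorname{supp}F$ be the set of coordinates that do not vanish identically on $F$. Summing over the nonempty bounded faces of $Z$, we obtain
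$$\chi(M')=\sum_{F:\ \operatorname{supp}F\subseteq M'}(-1)^{\dim F}.$$
By (8) and inclusion–exclusion, some bounded face $F$ has support $M$. Choose $z$ in its relative interior, so that every $z_e>0$.

Call $S$ *tight* if $\kappa_z(S)=\kappa([v])$. Every $e\in M$ is split by a tight set. Otherwise we could increase $z_e$ indefinitely without leaving $F$.

**Step 2: a potential that separates all pairs.** Given $\sigma\in[0,1]^v$, give each vertex port the value of its vertex, each input the value $1$, and each output the value $0$. Put
$$
\Phi(\sigma)=\sum_{\text{edges }\{a,a'\}}|\sigma_a-\sigma_{a'}|+\sum_{e=\{u,u'\}\in M}z_e|\sigma_u-\sigma_{u'}|+\sum_uh_u\sigma_u .
$$
Then
$$\Phi(\sigma)=\int_0^1\kappa_z(\{u:\sigma_u>t\})\,dt\ge\kappa([v]).$$

Now let $\sigma$ be the average of the indicator vectors of the tight sets. Every term of $\Phi$ is convex. Hence $\sigma$ minimizes $\Phi$, and Jensen's inequality is an equality for each term. By Step 1, it follows that $\sigma_u\ne\sigma_{u'}$ for every $\{u,u'\}\in M$.

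**Step 3: moving the pairs together.** In each pair of $M$, set $\tau=+1$ at the vertex with smaller $\sigma$ and $\tau=-1$ at the other. Set $\tau=0$ at unmatched vertices, inputs and outputs. For small $t>0$ we have $\sigma+t\tau\in[0,1]^v$.

For an edge $E$, let $\partial_E\in\mathbb Z$ be the right derivative at $t=0$ of its term in $\Phi(\sigma+t\tau)$. Minimality gives
$$0\le\sum_E\partial_E-2\sum_ez_e+\sum_uh_u\tau_u .$$
Since $\sum|h_u|<1$ and $\sum_E\partial_E$ is an integer, $\sum_E\partial_E\ge0$.

Let $m_E$ be the number of ends of $E$ at matched vertices. Then $\partial_E\le m_E$ and $\sum_Em_E=2d|M|$. We claim that on every loop, the sum of $m_E-\partial_E$ is at least $4$.

All edges of a loop have $m_E=2$. Choose a port $a$ of the loop at which $\sigma$ is smallest. Its linked port is also in the loop, so $\tau_a=1$. Let $E=\{a,a'\}$ be its edge.

* If $\sigma_{a'}=\sigma_a$, then $\tau_{a'}=1$ for the same reason, and $\partial_E=0$.
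* If $\sigma_{a'}>\sigma_a$, then $\partial_E=\tau_{a'}-1\le0$.

Similarly, the edge $E'$ at a port where $\sigma$ is largest has $\partial_{E'}\le0$. If $E\ne E'$, the claim follows. If $E=E'$, this edge joins the two extreme ports, so $\partial_E=-2$ and the claim follows again.

Loops are disjoint, so $0\le\sum_E\partial_E\le2d|M|-4\,\ell(\Gamma,M)$. ∎

### Proof of (3)

Fix $j,b\le k$. Put $N=(dv+j+b)/2$ and $T=dD$, so that $N\le T\le n$. We may assume $N$ is an integer, since otherwise there are no diagrams.

Expand $\mathbb E_Y\|G_v^{b,j}\|_{\rm HS}^2$ using (7). The terms are indexed by $(\Gamma,M)$, $(\Gamma',M')$ and a bijection between their unmatched vertices. In particular $|M|=|M'|$.

The two matchings and the bijection together form a perfect matching of $2v$ vertices. There are $(2v-1)!!\le2^vv!$ of these. Fix one. It links corresponding ports of paired vertices. Also link corresponding inputs, and corresponding outputs, of the two copies. The links now form a perfect matching of all $4N$ ports. Apart from its coefficient, the term equals $n^s$, where $s$ is the number of cycles formed by the links and the edges of $\Gamma\sqcup\Gamma'$.

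Exactly $2N-2d|M|$ links join the two copies. A cycle that is not a loop of one copy uses at least two of them. By Lemma 4, every term with a nonzero coefficient has
$$s\le d|M|+(N-d|M|)=N,$$
and hence $n^s\le(n/T)^NT^s$.

The sum of $T^s$ over all pairings of the $4N$ ports is
$$T(T+2)\cdots(T+4N-2)\le(5T)^{2N}.$$
This is Wick's formula for $\mathbb E|g|^{4N}$, with $g$ standard Gaussian in $\mathbb R^T$. Also $|\Delta(\Gamma,M)\Delta(\Gamma',M')|\le2^v$. Therefore
$$
\mathbb E_Y\|G_v^{b,j}\|_{\rm HS}^2\le\frac{2^v\cdot2^vv!}{v!^2\,j!\,b!}\,(25nT)^N=\frac{(4R^d)^v}{v!}\,\frac{R^j}{j!}\,\frac{R^b}{b!}.
$$
Since $R\ge k$, we have $\sum_{j\le k}R^j/j!\le(eR/k)^k$. Summing over $j$ and $b$ proves (3). ∎

## 4. Proof of Theorem 1

It is convenient to prove the theorem in dimension $n+1$. Let $\hat Y$ be the Gaussian tensor on $\mathbb R^{n+1}$, let $Y$ be its restriction to the first $n$ coordinates, and put $X=\operatorname{sos}_k(f_{\hat Y})$. Here $\|\cdot\|_p$ denotes the $L^p$ norm with respect to $\hat Y$.

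Every pseudo-expectation of level $k\ge d$ satisfies $L(f_A)^2\le L(f_A^2)\le\|A\|^2$. Thus $X$ is a $1$-Lipschitz function of $\hat Y$. Moreover
$$\mathbb EX\ge\mathbb E\max f_{\hat Y}\ge c\sqrt n.\tag{9}$$
Put $D=\lceil4k\log_2(7n/k)\rceil$. By Gaussian concentration it suffices to show
$$\mathbb EX\ge c\sqrt n\,(n/D)^{(d-2)/4}.\tag{10}$$
If $dD>n/2$, this follows from (9). So assume $dD\le n/2$. Then $4k+dD\le n$ and $n\ge16$.

**Positivity.** Apply Proposition 3 with $2k$ in place of $k$. Set
$$
\beta=\Big(\frac{D}{1100R^d}\Big)^{1/2},\qquad
\eta=\sum_{\substack{i,i'\le D\\ i+i'>D}}\beta^{i+i'}\|G_i\|_{\rm HS}\|G_{i'}\|_{\rm HS},\qquad
w=\eta+\sum_{v\le D}\beta^vw_v .
$$
By (2), for every $Y$ and every $p\in\mathcal P_{2k}$,
$$
\mathbb E_x[p^2w]\ \ge\ \Big|\sum_{i\le D}\beta^iG_ip\Big|^2\ \ge0.\tag{11}
$$

By hypercontractivity, the $L^4$ norm of $\|G_i\|_{\rm HS}$ is at most $3^{i/2}$ times its $L^2$ norm. For $v=i+i'>D$ we have $1/(i!\,i'!)\le2^v/v!\le(2e/D)^v$. Hence (3) gives
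$$
\|\eta\|_2\le\Big(\frac{eR}{2k}\Big)^{4k}\sum_{v>D}(v+1)\Big(\frac{24e\beta^2R^d}{D}\Big)^{v/2}
\le\Big(\frac{7n}{k}\Big)^{4k}2^{-D}\le1.\tag{12}
$$
We used $R\le5n$, $24e/1100<1/16$ and $v+1\le2^v$.

**Passing to the sphere.** Let
$$
\phi(x)=\frac{(2\sqrt n\,x,\ |x|^2-n)}{|x|^2+n},\qquad W(x)=\frac{(|x|^2+n)^{2k}}{\mathbb E(|x|^2+n)^{2k}}.
$$
The map $\phi$ takes values in the unit sphere of $\mathbb R^{n+1}$. Write $\mathbb E_W$ for expectation over $x$ reweighted by $W$, and define
$$L(P)=\mathbb E_W[\,w(x)\,P(\phi(x))\,].$$
This functional annihilates polynomials that vanish on the sphere. If $\deg p\le k$, then $(|x|^2+n)^kp(\phi(x))\in\mathcal P_{2k}$, so $L(p^2)\ge0$ by (11). Consequently
$$X\,L(1)\ge L(f_{\hat Y}).\tag{13}$$
If $L(1)=0$, both sides vanish by Cauchy–Schwarz.

**The mass.** The weight $W$ is a positive combination of the powers $|x|^{2i}$ with $i\le2k$. For even $r\le dD$ it follows that
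$$\mathbb E_W|x|^r\le(n+4k+r)^{r/2}\le(2n)^{r/2}.$$
The $r$-th moment of the inner product of two independent uniform unit vectors is at most $(r/n)^{r/2}$. For independent $x,x'$ with the reweighted law, we thus have $\mathbb E\langle x,x'\rangle^r\le(4nr)^{r/2}$, and the odd moments vanish. By (1), for $1\le v\le D$,
$$
\|\beta^v\,\mathbb E_Ww_v\|_2^2\le\Big(\frac{e\beta^2(4ndv)^{d/2}}{v}\Big)^v\le\Big(\frac{e\beta^2R^d}{D}\Big)^v=\Big(\frac e{1100}\Big)^v .
$$
Together with (12), this gives $\|L(1)\|_2\le3$.

**The objective.** Among the $w_v$, only $w_1=f_Y$ is correlated with a linear function of $\hat Y$. Also $\|\mathbb E_Wf_{\hat Y}(\phi(x))\|_2\le1$. Using (12),
$$
\mathbb E\,L(f_{\hat Y})\ge\beta\,\mathbb E_W\Big(\frac{2\sqrt n\,|x|^2}{|x|^2+n}\Big)^d-1 .
$$
By Chebyshev's inequality, $|x|^2\ge n/2$ with probability at least $1/2$. This remains true after reweighting, because $W$ increases with $|x|$. Hence $\mathbb E\,L(f_{\hat Y})\ge c\beta n^{d/2}-1$.

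Since $\operatorname{Var}X\le1$, taking expectations in (13) yields
$$3(\mathbb EX+1)\ge\|X\|_2\|L(1)\|_2\ge c\beta n^{d/2}-1 .$$
Finally, $\beta n^{d/2}=c\sqrt n\,(n/D)^{(d-2)/4}$, and (9) absorbs the additive constants. This proves (10). ∎

## 5. Proof of Theorem 2(b)

Put $m=n-1$. Theorem 1 with $d=3$ gives an absolute $\delta\in(0,1/2)$ with the following property for large $m$. There are a cubic form $g$ on $\mathbb R^m$ and a pseudo-expectation $L$ of level $r=\lfloor\delta m\rfloor\ge3$ such that
$$\|g\|_\infty=1,\qquad L(g)\ge4 .$$

We first record the crude bound
$$|L(q)|\le2\cdot5^m\|q\|_\infty\qquad(\deg q\le2r).\tag{14}$$
Suppose $q=f_Q$ with $Q$ symmetric of order $j\le2r\le m$. By Cauchy–Schwarz, the $j$-th moment tensor of $L$ has Hilbert–Schmidt norm at most $1$, so $|L(q)|\le\|Q\|$. For Gaussian $x\in\mathbb R^m$, the top Hermite component of $q$ gives
$$j!\,\|Q\|^2\le\mathbb E\,q(x)^2\le(3m)^j\|q\|_\infty^2 .$$
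Thus $\|Q\|\le e^{3m/2}\|q\|_\infty\le5^m\|q\|_\infty$. On the sphere, the even and odd parts of a general $q$ agree with forms, and (14) follows.

We now shrink this example. Let $B\ge2$ be a large absolute constant and put $h=m/(2Bk)$. On $\mathbb R\times\mathbb R^m$ define
$$f(x_0,z)=x_0^3+\tfrac32x_0|z|^2+h\,g(z).$$
On the sphere, $(x_0^3+\frac32x_0|z|^2)^2=1-\frac34|z|^4-\frac14|z|^6$. Since $f$ is odd,
$$\|f\|_\infty=\max f\le\max_{s\ge0}\big(1-\tfrac38s^4+hs^3\big)=1+2h^4 .$$
It suffices to prove $\operatorname{sos}_k(f)\ge1+\frac52h^4$.

Suppose this fails. Then $1+\frac52h^4-f=|p|^2$ on the sphere, for a vector $p$ of polynomials of degree at most $k$. For unit $u\in\mathbb R^m$ put
$$\psi(t,u)=p(\cos t,\,u\sin t),\qquad t_0=\arcsin h\le2h .$$
We have $f(\cos t_0,hu)=a+h^4g(u)$ for a constant $a\ge1-h^4$. So $|\psi(t_0,\cdot)|^2$ agrees on the sphere with a cubic polynomial $q_0$ satisfying
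$$L(q_0)\le-h^4/2.\tag{15}$$

For real $t$,
$$|\psi(t,u)|^2\le\tfrac52h^4+\tfrac12(1-\cos t)^2(2+\cos t)+h|t|^3\le4(t^2+h^2)^2 .$$
As a function of $t$, $\psi$ is a trigonometric polynomial of degree at most $k$. Apply the maximum principle to $e^{ikt}\psi/(t+ih)^2$ in the upper half-plane, and use conjugation for the lower one. This gives
$$|\psi(t,u)|\le2(|t|+h)^2e^{k|t|}\qquad(t\in\mathbb C).$$
On the circle $|t|=2Bh$ the right side is at most $18B^2h^2e^m$.

Let $\psi_r(u)$ be the Taylor polynomial of $\psi(\cdot,u)$ of degree $r$ at $0$, evaluated at $t_0$. It is a polynomial of degree at most $r$ in $u$. Cauchy's estimates give
$$|\psi(t_0,u)-\psi_r(u)|\le\theta h^2,\qquad\theta=36e^mB^{1-r}.$$
Since $r-1\ge\delta m/2$, we can choose $B$ so that $42\cdot5^m\theta<1/2$.

As $|\psi(t_0,u)|\le10h^2$, we get $\big\|q_0-|\psi_r|^2\big\|_\infty\le21\theta h^4$. Now (14) and $L(|\psi_r|^2)\ge0$ imply $L(q_0)>-h^4/2$, contradicting (15). ∎

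## 6. Proof of Theorem 2(a)

We use two classical results.

* **Banach [21].** The symmetric multilinear form associated with a form $q$ has norm $\|q\|_\infty$.
* **Reznick [19].** Suppose a form $q$ of even degree $j$ on $\mathbb R^n$ satisfies $1\le q\le3$ on the sphere. Then $|z|^{2N}q(z)$ is a sum of squares for all $N\ge C_jn$.

### A dimension-free local inequality

**Lemma 5.** *Let $\Lambda$ be a linear functional on polynomials of degree at most $6$ in $z\in\mathbb R^n$, nonnegative on squares. Suppose $\Lambda(1)=1$, $\Lambda(z)=0$, and $|\Lambda(q)|\le\|q\|_\infty$ for every form $q$ of degree at most $6$. If $\deg P\le3$ and $P+|z|^4\ge0$ on $\mathbb R^n$, then $\Lambda(P)\ge-C$ for an absolute constant $C$.*

*Proof.* Write $P=a+\langle b,z\rangle+\langle z,Hz\rangle+S(z)$, with $S$ a cubic form. Comparing $z$ and $-z$ gives
$$|\langle b,z\rangle+S(z)|\le a+\langle z,Hz\rangle+|z|^4 .\tag{16}$$
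In particular $a\ge0$ and $H\succeq-2\sqrt a\,I$. Put $A=(H+(3\sqrt a+1)I)^{1/2}$, so that $A^2\succeq(1+\sqrt a)I$.

Using (16) at $z$ and $2z$ to eliminate $b$, we find
$$|S(z)|\le a/2+|Az|^2+3|z|^4 .$$
Apply this at $z=|Au|\,u$ for a unit vector $u$, noting that $a\le|Au|^4$. By homogeneity,
$$|S(z)|\le5\,|Az|\,|z|^2.\tag{17}$$

Let $E^2=\Lambda(|Az|^2)$. For $l\ge1$, let $V_l$ be the spectral subspace of $A$ for $[2^{l-1},2^l)$. Write $z_l,z_{<l},z_{>l}$ for the corresponding projections of $z$. Grouping the terms of $S(z,z,z)$ by their median index gives
$$
S(z)=\sum_l\big[6S(z_{>l},z_l,z_{<l})+3S(z_{>l},z_l,z_l)+3S(z_l,z_l,z_{<l})+S(z_l,z_l,z_l)\big].
$$

For unit vectors, (17) and polarization give $|S(\xi,\zeta,\omega)|\le C(|A\xi|+|A\zeta|+|A\omega|)$. On $V_{\ge l}\times V_l\times V_{\le l}$ the right side is at most $C|A\xi|$. On these subspaces we can therefore write
$$S(\xi,\zeta,\omega)=\langle A\xi,B_l(\zeta,\omega)\rangle,\qquad|B_l(\zeta,\omega)|\le C|\zeta||\omega|,$$
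with $B_l$ bilinear.

For $\omega\in\{z_l,z_{<l}\}$, we have $|B_l(z_l,\omega)|^2=\langle z_l,K(z)\rangle$ for a homogeneous cubic map $K$ with $|K(z)|\le C|z|^3$. By Cauchy–Schwarz and the hypothesis on forms,
$$\Lambda(|B_l(z_l,\omega)|^2)\le C\,\Lambda(|z_l|^2)^{1/2}\le C2^{-l}E .$$
A second application of Cauchy–Schwarz gives
$$|\Lambda(S)|\le\sum_{l\ge1}CE(2^{-l}E)^{1/2}\le CE^{3/2}.$$
Hence $\Lambda(P)\ge a-3\sqrt a-1+E^2-CE^{3/2}\ge-C$. ∎

### Localization

After replacing $f$ by $(\max f-f)/(2\|f\|_\infty)$, we may assume $0\le f\le1$ on the sphere. We must show $L(f)\ge-C(n/k)^4$ for every pseudo-expectation $L$ of level $k$.

**A nonnegative extension.** On the sphere, write $f=f_{d-1}+f_d$, where $f_j$ is a form of degree $j$ with $\|f_j\|_\infty\le1$. Let $s=|x|^2-1$, and let $\tau_j(s)$ be the cubic Taylor polynomial of $(1+s)^{-j/2}$. For $s\ge-1$,
$$|(1+s)^{j/2}\tau_j(s)-1|\le Cs^4(1+s^2)^d .$$
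It follows that
$$F=f_{d-1}\tau_{d-1}(s)+f_d\,\tau_d(s)+2Cs^4(1+s^2)^d$$
is nonnegative on $\mathbb R^n$. It equals $f$ on the sphere and has degree at most $J=4d+8$. On the ball of radius $4$ it is bounded by a constant depending only on $d$.

**The kernel.** Choose $N\le Cn$ so that Reznick's theorem applies in all even degrees up to $2J$. Put $a=2(N+n+J)$ and assume $k\ge3a$. Let $m\ge3$ be the largest odd integer not exceeding $k/a$.

For unit vectors $x,u$ at angle $\theta$, define
$$
Q=\frac{\sin(m\theta/2)}{m\sin(\theta/2)},\qquad K_u(x)=\gamma\,|x-u|^{2N}Q^{2a}.
$$
Here $Q$ is a polynomial of degree $(m-1)/2$ in $\langle x,u\rangle$. The constant $\gamma$ is chosen so that $\int K_u(x)\,du=1$ for unit $x$, where $du$ is the uniform probability measure. Note that $N+a(m-1)/2+J\le k$.

Under $K_u(x)\,du$, the variable $y=m^2|x-u|^2/4$ has density on $[0,m^2]$ proportional to
$$y^\alpha(1-y/m^2)^{(n-3)/2}Q^{2a},\qquad\alpha=N+(n-3)/2 .$$
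For $y\le1$ we have $Q\ge1/2$, so this expression has integral at least $2^{-n}4^{-a}/(\alpha+1)\ge16^{-a}$. Also $Q^2\le1/y$ and $\alpha+J+1\le a/2$. Its integral against $y^J$ over $y\ge256$ is therefore at most $16^{-a}$. The mean of $y^J$ is thus at most $257^J$, and
$$
\int K_u(x)\,|x-u|^{2J}\,du\le(33/m)^{2J}.\tag{18}
$$
By rotation invariance, the left side is constant on the sphere.

**Local moments.** The measure $d\nu=L(K_u)\,du$ is a probability measure. When $L(K_u)>0$, put
$$L_u(P)=\frac{L(K_uP)}{L(K_u)}\quad(\deg P\le2J),\qquad r_u=L_u(|x-u|^{2J})^{1/(2J)}.$$
When $L(K_u)=0$, Cauchy–Schwarz gives $L(K_uF)=0$. Thus, using (18) and Hölder's inequality,
$$L(f)=\int L_u(F)\,d\nu,\qquad\int r_u^4\,d\nu\le(33/m)^4\le C(n/k)^4 .$$
It remains to prove $L_u(F)\ge-Cr_u^4$.

Each $L_u$ is a pseudo-expectation of level $J$. Since $4-|x-u|^2=|x+u|^2$ on the sphere, $r_u\le2$. The sequence $L_u(|x-u|^{2i})$ is log-convex, so its terms are at most $r_u^{2i}$ for $i\le J$.

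Let $q$ be a form of even degree $j\le2J$. Reznick's theorem, applied to $2|z|^j\pm q(z)/\|q\|_\infty$, gives
$$|L_u(q(x-u))|\le2\|q\|_\infty r_u^j.\tag{19}$$
The multiplier it requires is the factor $|x-u|^{2N}$ in $K_u$. For odd $j\le J$, write $q=\langle z,\nabla q/j\rangle$. Then Cauchy–Schwarz, Banach's theorem and the even case give (19) again.

Let $\bar x=L_u(x)$. Then $|\bar x|\le1$ and $|\bar x-u|\le r_u$. Expanding binomially and using Banach's theorem, we obtain from (19)
$$|L_u(q(x-\bar x))|\le\|q\|_\infty(4r_u)^j\qquad(j\le J)\tag{20}$$
for all forms $q$ of degree $j$.

**Conclusion.** Write $F(\bar x+\xi)=\sum_jF_j(\xi)$ in homogeneous parts. Restricting to lines shows $\|F_j\|_\infty\le C$. If $r_u=0$, then $L_u(F)=F(\bar x)\ge0$ by (20). So assume $r_u>0$.

By (20) and $r_u\le2$, the terms with $j\ge4$ contribute at most $Cr_u^4$ in absolute value. For a suitable $C_1$ depending only on $d$,
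$$F_0+F_1(\xi)+F_2(\xi)+F_3(\xi)+C_1|\xi|^4\ge0\qquad(\xi\in\mathbb R^n).$$
For $|\xi|\le1$ this follows from $F\ge0$, and for $|\xi|\ge1$ from the bounds on $F_j$.

Substitute $\xi=x-\bar x=4r_uz$ and divide by $C_1(4r_u)^4$. By (20), Lemma 5 applies, so the terms with $j\le3$ contribute at least $-Cr_u^4$. Hence $L_u(F)\ge-Cr_u^4$. ∎
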